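\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\p}{\partial}
\newcommand{\bp}{\bar\partial}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\X}{\mathcal X}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sing}{Sing}

\begin{document}
\title{Hodge theory of degenerating K\"ahler-Einstein metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
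We prove that the Weil-Petersson metric of K\"ahler-Einstein manifolds with $c_1\neq0$ is a limit of Hodge metrics of cyclic covers, uniformly along non-collapsing degenerations to stable varieties. This gives the exact rate at which the metrics degenerate, for arbitrary log terminal singularities. When the rate is unbounded, it is determined by the germ of the family along the singular set, and for a smooth total space it is given by the minimal exponent.
\end{abstract}

\section{Introduction}

By the work of Donaldson-Sun \cite{DS1,DS2}, non-collapsed limits of polarized K\"ahler-Einstein manifolds are log terminal varieties with algebraic tangent cones. Sun \cite{Sun} turned from the limit to the way in which it is reached. He proved that the singularities form through a finite tree of bubbles, and asked whether this process is determined by the local algebraic geometry of the family. Odaka \cite{Odaka} constructed algebraic candidates for the bubbles, and de Borbon-Spotti \cite{dBS} computed the bubbles in low dimensional models. The general metric theory is qualitative. It produces limits along subsequences, and it does not say how fast the metrics degenerate.

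In this paper we determine the speed of the degeneration, measured in $L^2$, and how it is distributed over the singular set. The $L^2$ speed is the Weil-Petersson metric. For Calabi-Yau manifolds it is a Hodge metric by the Tian-Todorov formula \cite{Tian87,Todorov}, so its boundary behavior follows from the work of Schmid \cite{Schmid}; see \cite{Wang}. The same holds for flat cone metrics on the sphere \cite{DM,Thurston}, which Spotti \cite{Spotti} takes as the model for a multiscale theory of K\"ahler-Einstein moduli. When $c_1\neq0$ the Weil-Petersson metric depends on the solution of a Monge-Amp\`ere equation. Its potential is known to extend continuously to the boundary \cite{LWX,SSW}, and its asymptotics are classical for curves \cite{Masur}, where the degeneration collapses. To our knowledge no general asymptotic formula was known for non-collapsing degenerations.

We fix a sign $\kappa\in\{1,-1\}$ and consider compact complex manifolds $X$ of dimension $n$ such that $L=-\kappa K_X$ is ample. A Hermitian metric $e^{-\phi}$ on $L$ has a curvature form $\omega_\phi=i\p\bp\phi$, and it defines a volume form
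$$dV_\phi=e^{-\kappa\phi}\,i^{n^2}dz\wedge d\bar z .$$
We call $\phi$ \emph{positive} if it is smooth and $\omega_\phi>0$. In this case we put, for $\eta\in H^1(X,T_X)$,
\begin{equation}\label{e:N}
N_\phi(\eta)=\min_{\mu\in\eta}\int_X|\mu|^2_{\omega_\phi}\,dV_\phi ,
\end{equation}
where $\mu$ runs over the Dolbeault representatives of $\eta$. The metric is K\"ahler-Einstein when $\omega_\phi^n$ is a constant multiple of $dV_\phi$. We then normalize $\int_XdV_\phi=1$, and $N_\phi(\eta)=\|\eta\|^2_{WP}$.

Let $k\geq3$ be such that $kL$ is very ample, and let $s\in H^0(X,kL)$ have a smooth zero divisor. The cyclic cover $Y=\{y\in L\mid y^k=s\}$ carries the holomorphic $n$-form $\Omega=y^{-\kappa}$.

\begin{definition}
Let $\eta$ be the Kodaira-Spencer class of a holomorphic deformation of $X$ over a disc. Each holomorphic extension of $s$ gives a deformation of $(Y,\Omega)$. Let $\theta\in H^{n-1,1}(Y)$ be the $(n-1,1)$ component of the Gauss-Manin derivative of $\Omega$. We set
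$$H_s(\eta)=\min\ \frac1k\Big|\int_Y\theta\wedge\bar\theta\,\Big|,$$
where the minimum is over all extensions of $s$.
\end{definition}

This quantity is purely Hodge-theoretic. If $X$ is K\"ahler-Einstein, we consider all such $s$ with $\sup_X|s|\leq1$ in the K\"ahler-Einstein metric, and define
$$H^{(k)}(\eta)=\inf_sH_s(\eta)\quad(\kappa=1),\qquad H^{(k)}(\eta)=\sup_sH_s(\eta)\quad(\kappa=-1).$$

\begin{definition}
A \emph{stable non-collapsing degeneration} is a flat projective $\mathbb Q$-Gorenstein family $\pi:\X\to\Delta$ over a disc such that
\begin{itemize}
\item $L=-\kappa K_{\X/\Delta}$ is relatively ample;
\item for $t\ne0$ the fiber $X_t$ is smooth and the Kodaira-Spencer class of $\p_t$ is non-zero;
\item $X_0$ is log terminal, and it is K-stable if $\kappa=1$.
\end{itemize}
\end{definition}

We shrink $\Delta$ whenever convenient. Then every $X_t$ has a unique normalized K\"ahler-Einstein metric $\phi_t$. Our first result is a Tian-Todorov formula for $c_1\neq0$.

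\begin{theorem}[Hodge formula]\label{t:formula}
Let $X$ be K\"ahler-Einstein and let $\epsilon>0$. For all sufficiently divisible $k$ and all $\eta$ as above,
$$0\leq\kappa\big(H^{(k)}(\eta)-\|\eta\|^2_{WP}\big)\leq\epsilon\|\eta\|^2_{WP}.$$
In a stable non-collapsing degeneration, the same $k$ works for all $X_t$ with $t\neq0$ small.
\end{theorem}

The error is relative and uniform, so the formula remains useful when $\|\p_t\|_{WP}$ blows up.

\begin{theorem}[Exact asymptotics]\label{t:asymp}
For every stable non-collapsing degeneration there are $c>0$, $a\in\mathbb Q_{>0}$ and $m\in\mathbb Z$ such that, as $t\to0$,
$$\|\p_t\|^2_{WP}=(c+o(1))\,w(t),\qquad w(t)=|t|^{2a-2}\,\big|\log|t|\big|^m .$$
\end{theorem}

Next we locate the energy. Let $\mu_t$ be the harmonic representative of the Kodaira-Spencer class of $\p_t$. It is the variation of the K\"ahler-Einstein metric in the natural gauge. By a \emph{relative volume form} on $\X$ we mean an expression $\chi$ which is locally $f|\Theta|^{2/r}$, where $f$ is a function and $\Theta$ generates $rK_{\X/\Delta}$. We put $I_\chi(t)=\int_{X_t}\chi$.

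\begin{theorem}[Localization of the energy]\label{t:energy}
For every stable non-collapsing degeneration the following hold.
\begin{enumerate}
\item The measures $\|\p_t\|_{WP}^{-2}\,|\mu_t|^2dV_{\phi_t}$ converge weakly as $t\to0$ to a probability measure $\nu$ on $X_0$.
\item $\|\p_t\|_{WP}$ is unbounded if and only if $\p_t\p_{\bar t}I_\chi$ is unbounded for some smooth $\chi$. In this case $w$ is the largest order of growth of these functions. The limit
$$\mathfrak m(\chi)=-\lim_{t\to0}w(t)^{-1}\p_t\p_{\bar t}I_\chi(t)$$
exists, and it extends to a positive functional on continuous $\chi$, supported on $\Sing X_0$. Moreover
$$c=\mathfrak m(dV_{\phi_0}),\qquad\int f\,d\nu=c^{-1}\,\mathfrak m(f\,dV_{\phi_0}).$$
\end{enumerate}
\end{theorem}

In the unbounded case, $a$, $m$ and $\mathfrak m$ therefore depend only on the germ of $\pi$ along $\Sing X_0$. The K\"ahler-Einstein equation enters only through the values of $\phi_0$ on that set.

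When $\X$ is smooth, let $b(s)$ be the Bernstein-Sato polynomial of the function $t$ near $X_0$. The \emph{minimal exponent} $\tilde\alpha$ is the negative of the largest root of $b(s)/(s+1)$. We denote by $r$ the multiplicity of this root.

\begin{corollary}[Minimal exponent]\label{c:minexp}
Suppose that $\X$ is smooth and $X_0$ is singular. Then
$$\|\p_t\|_{WP}^2=(c+o(1))\cdot\begin{cases}|t|^{2\tilde\alpha-4}\,\big|\log|t|\big|^{r-1}&\text{if }\tilde\alpha<2,\\ \big|\log|t|\big|^{r}&\text{if }\tilde\alpha=2,\\ 1&\text{if }\tilde\alpha>2.\end{cases}$$
\end{corollary}

\begin{remark}
There is no assumption on the tangent cones of $X_0$, the singularities need not be isolated, and no subsequence is taken. For ordinary double points the rate is $|t|^{-1}$ if $n=2$, is $|\log|t||$ if $n=3$, and is constant if $n\geq4$. The strictly K-semistable singularity $x_1^2+x_2^2+x_3^2+x_4^4=0$ considered in \cite{Sun} has a tangent cone with singular link. For its smoothing $x_1^2+x_2^2+x_3^2+x_4^4=t$ we have $\tilde\alpha=7/4$, and the rate is $|t|^{-1/2}$.
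\end{remark}

\begin{remark}
We do not prove Sun's conjecture on the algebraicity of the minimal bubbles themselves \cite[Conjecture 5.4]{Sun}. Our results answer his question for the rate and the distribution of the energy. Fano limits with infinite automorphism group are covered only under an extra hypothesis; see Section \ref{s:discussion}.
\end{remark}

The proofs rest on two estimates that involve no curvature bound. The first says that $N_\phi$ is monotone in $\phi$, so that $\log N_\phi$ is Lipschitz for the $C^0$ norm of the potential. The second says that for a Fubini-Study metric of degree $k$, the norm $N_\phi$ agrees with the curvature of a fiber integral up to a relative error $1/(k-1)$. Averaging over the linear system then turns the fiber integral into periods.

Several ingredients come from earlier work. Harmonic lifts are due to Siu \cite{Siu} and Schumacher \cite{Schumacher}. The computation in Section \ref{ss:fiber} is a form of Berndtsson's curvature formula \cite{B09,B11}. The primitivity of twisted harmonic forms in the middle degree is used by Berndtsson-P\u aun-Wang \cite{BPW} and Naumann \cite{Naumann}. The idea of studying Kodaira-Spencer classes through the Hodge theory of cyclic covers goes back to Viehweg-Zuo \cite{VZ}.

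\section{Preliminaries}

\subsection{Harmonic forms}

We call the minimizer in \eqref{e:N} $\phi$-\emph{harmonic}. We write $\tr(\mu\bar\mu)=\mu^i_{\bar j}\,\overline{\mu^j_{\bar i}}$, which does not involve a metric.

\begin{lemma}\label{l:harm}
If $\mu$ is $\phi$-harmonic, then $\p_i(\mu^i_{\bar j}e^{-\kappa\phi})=0$ and $|\mu|^2=\tr(\mu\bar\mu)$.
\end{lemma}
\begin{proof}
View $\mu$ as an $(n-1,1)$-form $\alpha$ with values in $-K_X$, and give this bundle the metric $e^{-\kappa\phi}$, of curvature $\kappa\omega_\phi$. Up to a constant, the $L^2$ norm of $\alpha$ is the integral in \eqref{e:N}. So $\alpha$ is $\bp$-harmonic. The Bochner-Kodaira identity $\Delta''-\Delta'=\kappa[\omega_\phi,\Lambda]$ has zero right hand side on $n$-forms. Hence $D'\alpha=0$, which is the first claim. Then $(D'\bp+\bp D')\alpha=0$ gives $\omega_\phi\wedge\alpha=0$. This means that the matrix of $\mu$ in a unitary frame is symmetric, which gives the second claim.
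\end{proof}

\begin{lemma}\label{l:mono}
Let $\phi_\tau$ be a smooth path of positive metrics, and let $\mu_\tau\in\eta$ be $\phi_\tau$-harmonic. Then
\begin{equation}\label{e:firstvar}
\frac{d}{d\tau}N_{\phi_\tau}(\eta)=-\kappa\int_X\dot\phi_\tau\,|\mu_\tau|^2dV_{\phi_\tau}.
\end{equation}
In particular, if $\phi,\phi'$ are positive and $\kappa\phi'\geq\kappa\phi-C$, then $N_{\phi'}\leq e^CN_\phi$.
\end{lemma}
\begin{proof}
The harmonic spaces have constant dimension, so $\mu_\tau$ is smooth in $\tau$, and $\dot\mu_\tau=\bp v$ for a vector field $v$. Differentiate $N_{\phi_\tau}(\eta)=\int\tr(\mu_\tau\bar\mu_\tau)\,dV_{\phi_\tau}$. The terms containing $\dot\mu_\tau$ are
$$\int\p_{\bar j}v^i\,\overline{\mu^j_{\bar i}}\,dV_{\phi_\tau}$$
and its conjugate. They vanish after an integration by parts, by Lemma \ref{l:harm}. The remaining term is \eqref{e:firstvar}. For the last statement use the linear path from $\phi$ to $\phi'$.
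\end{proof}

\subsection{Fiber integrals}\label{ss:fiber}

Consider a smooth family over a disc with coordinate $t$, and a smooth metric $\phi$ on $L$ over the total space. From now on $\p$ and $\bp$ applied to a function of $t$ denote $\p_t$ and $\p_{\bar t}$. Put $Z_\phi(t)=\int_{X_t}dV_\phi$.

Let $V=\p_t+v^i\p_i$ be a smooth lift of $\p_t$. Then $\mu^i_{\bar j}=\p_{\bar j}v^i$ represents the Kodaira-Spencer class $\eta$. The divergence of $V$ with respect to $dV_\phi$ is the globally defined function
$$u=\p_iv^i-\kappa V(\phi).$$
We write $\omega(V,\bar V)=\phi_{A\bar B}V^A\overline{V^B}$, with indices running over the total space.

\begin{lemma}\label{l:second}
We have $\p Z_\phi=\int u\,dV_\phi$ and
$$\p\bp Z_\phi=\int\big(|u|^2-\kappa\,\omega(V,\bar V)-\tr(\mu\bar\mu)\big)\,dV_\phi .$$
\end{lemma}
\begin{proof}
For any function $f$ we have $\p\int f\,dV_\phi=\int(Vf+fu)\,dV_\phi$, and similarly for $\bp$. Hence $\p\bp Z_\phi=\int(\bar Vu+|u|^2)\,dV_\phi$. The functions $\xi^i=\bar V(v^i)$ are the components of a vertical vector field, and
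$$\p_i\xi^i=\bar V(\p_iv^i)+\tr(\mu\bar\mu).$$
Therefore
$$\bar Vu=(\p_i\xi^i-\kappa\,\xi^i\phi_i)-\tr(\mu\bar\mu)-\kappa\,\omega(V,\bar V).$$
The first term is a divergence, so its integral is zero.
\end{proof}

For a positive function $Z(t)$ we define
$$B(Z)=-\p\bp Z+\frac{\kappa+1}{2}\,\frac{|\p Z|^2}{Z}.$$
So $B(Z)=-Z\,\p\bp\log Z$ if $\kappa=1$, and $B(Z)=-\p\bp Z$ if $\kappa=-1$.

Suppose that $\phi$ is positive on the fibers and $i\p\bp\phi\geq0$ on the total space. Its geodesic curvature is
$$g(\phi)=\omega(V,\bar V)-\big|(\iota_V\omega)|_{X_t}\big|^2\geq0,$$
and this does not depend on $V$.

\begin{lemma}\label{l:bern}
In this situation, $\kappa\big(B(Z_\phi)-N_\phi(\eta)\big)\geq\int g(\phi)\,dV_\phi$.
\end{lemma}
\begin{proof}
Choose $V$ so that $\mu$ is $\phi$-harmonic on the given fiber. If $\kappa=-1$, the claim is immediate from Lemmas \ref{l:harm} and \ref{l:second}. If $\kappa=1$, these lemmas give
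$$B(Z_\phi)-N_\phi(\eta)=\int\omega(V,\bar V)\,dV_\phi-\int|u-u_0|^2dV_\phi,$$
where $u_0$ is the mean of $u$. By Lemma \ref{l:harm} we have $\p_{\bar j}u=-\phi_{A\bar j}V^A$. H\"ormander's estimate gives $\int|u-u_0|^2dV_\phi\leq\int|\bp u|^2dV_\phi$, and the claim follows.
\end{proof}

\subsection{Cyclic covers}\label{ss:covers}

For a holomorphic family of sections $s$ of $kL$ with smooth divisors, put $\phi_s=\frac1k\log|s|^2$ and $Z_s=\int dV_{\phi_s}$. Then $Z_s=h(\Omega,\Omega)$, where
$$h(\alpha,\beta)=\frac{i^{n^2}}k\int_Y\alpha\wedge\bar\beta$$
is flat for the Gauss-Manin connection $\nabla$. The class $\nabla\Omega$ is primitive and lies in $H^{n,0}\oplus H^{n-1,1}$. By the Hodge-Riemann relations,
$$\p\bp Z_s=\|(\nabla\Omega)^{n,0}\|^2-\|\theta\|^2 .$$
The form $(\nabla\Omega)^{n,0}$ lies in the same eigenspace of the covering group as $\Omega$.

If $\kappa=1$, this eigenspace of $H^{n,0}(Y)$ is $\C\Omega$. Hence $\|\theta\|^2=B(Z_s)$.

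If $\kappa=-1$, it consists of the forms $\sigma y^{1-k}$ with $\sigma\in H^0(X,kL)$. Changing the $t$-derivative of $s$ by $\sigma$ changes $\nabla\Omega$ by $\frac1k\sigma y^{1-k}$. One sees this by differentiating the periods on the complement of the ramification divisor, to which the eigenspace restricts injectively. So $\theta$ does not depend on the extension of $s$, and $(\nabla\Omega)^{n,0}$ can be made zero.

In conclusion, with the extrema taken over the extensions of $s$,
\begin{equation}\label{e:HB}
H_s(\eta)=\min B(Z_s)\quad(\kappa=1),\qquad H_s(\eta)=\max B(Z_s)\quad(\kappa=-1).
\end{equation}

We say that a function on a punctured disc is \emph{of Hodge type} if it equals $(c+o(1))|t|^{2p}|\log|t||^l$ as $t\to0$, for some $c>0$, $p\in\mathbb Q$ and $l\in\mathbb Z$. The quotient of two such functions has a limit in $[0,\infty]$.

\begin{lemma}\label{l:schmid}
Let $\pi:\X\to\Delta$ be a stable non-collapsing degeneration. Let $s$ be a section of $kL$ on $\X$ whose divisor on some smooth fiber is smooth. Then near $t=0$ the function $H_s(\p_t)$ is either identically zero or of Hodge type.
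\end{lemma}
\begin{proof}
We first recall that if $e\neq0$ is a holomorphic section with moderate growth of a polarized integral variation of Hodge structure on $\Delta^*$, then $\|e\|^2$ is of Hodge type. After a base change the monodromy is $\exp\mathsf N$ with $\mathsf N$ nilpotent. Writing $t=e^{2\pi iz}$ and $z=x+iy$, we have $e=t^p\exp(z\mathsf N)(v+O(t))$ with $v\neq0$. Let $\Phi$ be the period map, and let $\mathsf H$ be a real infinitesimal isometry which splits the weight filtration and satisfies $[\mathsf H,\mathsf N]=-2\mathsf N$. By Schmid's theorem, the rescaled period map $y^{\mathsf H/2}\exp(-x\mathsf N)\Phi(z)$ converges in the period domain as $y\to\infty$ (\cite{Schmid}; see also \cite[Section 2.5]{SS}). Since
$$y^{\mathsf H/2}\exp(-x\mathsf N)\exp(z\mathsf N)v=\exp(i\mathsf N)\,y^{\mathsf H/2}v,$$
we get $\|\exp(z\mathsf N)v\|^2=(c+o(1))y^l$, where $l$ is the highest weight occurring in $v$. The remainder $O(t)$ is negligible.

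Now the divisors of $s$ are smooth for all small $t\neq0$, because the bad values of $t$ form a proper analytic subset of $\Delta$. By definition, $H_s(\p_t)$ is the squared Hodge distance from $\nabla\Omega$ to the subspace spanned by $H^{n,0}(Y_t)$ and the derivatives of $\Omega$ in the directions of the sections of $kL$. All of these are given by sections of moderate growth, by the regularity theorem \cite{Deligne} and the nilpotent orbit theorem \cite{Schmid}. Choose among them a basis $e_1,\dots,e_q$ of the subspace over a small punctured disc. Then
$$H_s(\p_t)=\frac{\|\nabla\Omega\wedge e_1\wedge\dots\wedge e_q\|^2}{\|e_1\wedge\dots\wedge e_q\|^2},$$
and the first paragraph applies to the exterior powers of the primitive cohomology.
\end{proof}

\subsection{Stable non-collapsing degenerations}\label{ss:deg}

A \emph{Fubini-Study metric of degree $k$} is a metric
$$\phi=\frac1k\log\sum_{i=0}^M|s_i|^2,$$
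where the $s_i$ are sections of $kL$, not necessarily independent, which embed the fibers in $\PP^M$. Replacing the $s_i$ by their suitably normalized monomials of degree $j$ presents the same $\phi$ as a Fubini-Study metric of degree $jk$. The number of these monomials grows polynomially in $j$.

Fix one such metric $\psi$ on $\X$, coming from an embedding $\X\subset\PP^{M_0}\times\Delta$ by a complete linear system of large degree. We use the following known results.
\begin{enumerate}
\item[(A)] For every Fubini-Study metric $\phi$ there is $p>1$ such that the densities $dV_\phi/\omega_\phi^n$ are bounded in $L^p(X_t,\omega_\phi^n)$, uniformly in $t$. This holds because $(\X,X_0)$ is purely log terminal; see \cite[Lemma 4.4]{DGG} and \cite[Section 3]{GGZ}. In particular $I_\chi$ is continuous at $t=0$.
\item[(B)] The functions $\phi_t-\psi$ are uniformly bounded, and they converge locally uniformly on the regular part of $X_0$ to $\phi_0-\psi$. The diameters of $(X_t,\omega_{\phi_t})$ are uniformly bounded. For $\kappa=1$ see \cite{SSY}, \cite[Theorem B]{PT} and Myers' theorem. For $\kappa=-1$ see \cite{Song,DGG}.
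\end{enumerate}

We call a metric $\phi$ on $L$ \emph{admissible} if it is positive on each $X_t$ with $t\neq0$, and continuous on $\X$ at the points of $X_0$.

\begin{lemma}\label{l:adm}
The family of K\"ahler-Einstein metrics is admissible, and $\omega_\psi\leq C\omega_{\phi_t}$ on $X_t$. For every admissible $\phi$ and every $\epsilon>0$ there is a Fubini-Study metric $\phi'$ with $\phi-\epsilon\leq\phi'\leq\phi$ near $X_0$.
\end{lemma}
\begin{proof}
The inequality follows from (B) and the Chern-Lu inequality, by the maximum principle applied to $\log\tr_{\omega_{\phi_t}}\omega_\psi-C(\phi_t-\psi)$.

Let $s_i$ be the sections defining $\psi$. By (B) they differ from an orthonormal basis for the K\"ahler-Einstein metric by a bounded matrix with bounded inverse. By \cite{DS1}, along a subsequence of any sequence $t_j\to0$, the embeddings therefore converge to a homeomorphism from the Gromov-Hausdorff limit onto $X_0$. Also the functions $\sum|s_i|^2e^{-k\phi_t}=e^{k(\psi-\phi_t)}$ are uniformly Lipschitz for the K\"ahler-Einstein metrics. So $\phi_{t_j}-\psi$ converges uniformly to a continuous function on $X_0$. By (B) this function is $\phi_0-\psi$, which proves admissibility.

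If $\phi$ is admissible, then $\phi|_{X_0}$ is continuous and plurisubharmonic. By \cite{CGZ} and Dini's theorem it is a uniform limit of restrictions of positive metrics on $\PP^{M_0}$. By \cite{Tian90} these are uniform limits of Fubini-Study metrics defined by homogeneous polynomials. The polynomials are defined on all of $\X$, so the last claim follows by continuity.
\end{proof}

\section{The Hodge formula}

In this section $X$ is smooth and $\eta$ is the Kodaira-Spencer class of a deformation of $X$ over a disc. We omit $\eta$ from the notation. Sections of $kL$ extend to the deformation by the Kodaira vanishing theorem.

\begin{proposition}\label{p:oneside}
Let $\phi$ be positive, and let $s\in H^0(X,kL)$ have a smooth divisor and satisfy $\phi_s\leq\phi$. Then $\kappa(H_s-N_\phi)\geq0$.
\end{proposition}
\begin{proof}
Choose any extension of $s$, and sections $s_i$ of $kL$ embedding the fibers. For $\rho>0$ put
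$$\phi^\rho=\frac1k\log\Big(|s|^2+\rho\sum|s_i|^2\Big).$$
We claim that
\begin{equation}\label{e:reg}
B(Z_{\phi^\rho})\longrightarrow B(Z_s)\qquad\text{as }\rho\to0.
\end{equation}
Since the divisors are smooth, a partition of unity gives a lift $V$ such that $V(s)/s$ is locally smooth. For this lift the integrands of Lemma \ref{l:second} for $\phi^\rho$ are bounded independently of $\rho$. Away from the divisor they converge to functions which extend smoothly. The volume forms $dV_{\phi^\rho}$ are dominated by an integrable one. So $Z_{\phi^\rho}$, $\p Z_{\phi^\rho}$ and $\p\bp Z_{\phi^\rho}$ converge boundedly to continuous functions of $t$. These must be $Z_s$, $\p Z_s$ and $\p\bp Z_s$, which proves \eqref{e:reg}.

Lemma \ref{l:bern} gives $\kappa(B(Z_{\phi^\rho})-N_{\phi^\rho})\geq0$. On $X$ we have $\phi^\rho\leq\phi+o(1)$, so Lemma \ref{l:mono} gives $\kappa(N_{\phi^\rho}-N_\phi)\geq-o(1)$. Hence $\kappa(B(Z_s)-N_\phi)\geq0$ for every extension of $s$, and \eqref{e:HB} finishes the proof.
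\end{proof}

For the reverse inequality we need good extensions. Let $\phi$ be a Fubini-Study metric of degree $k$ on $X$, and write $\mathbf s=(s_0,\dots,s_M)$. Fix a lift $V$ for which $\mu$ is $\phi$-harmonic on $X$. Given holomorphic extensions of the $s_i$, the Lie derivatives
$$\sigma_i=V(s_i)-k\kappa\,(\p_lv^l)\,s_i$$
are smooth sections of $kL$. Pointwise norms are taken with respect to $\phi$, so that $|\mathbf s|=1$. The extended sections define an extension of $\phi$, and a direct computation gives
\begin{equation}\label{e:usigma}
u=-\frac\kappa k\langle\boldsymbol\sigma,\mathbf s\rangle,\qquad\omega(V,\bar V)=\frac1k|\boldsymbol\sigma^\perp|^2,
\end{equation}
where $\boldsymbol\sigma^\perp$ is the component of $\boldsymbol\sigma$ orthogonal to $\mathbf s$.

\begin{proposition}\label{p:optimal}
The extensions can be chosen so that, on $X$,
$$\int|\boldsymbol\sigma|^2dV_\phi\leq\frac k{k-1}N_\phi,\qquad|B(Z_\phi)-N_\phi|\leq\frac{N_\phi}{k-1}.$$
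\end{proposition}
\begin{proof}
By Lemma \ref{l:harm} we have $\p_l\mu^l_{\bar j}=\kappa\,\phi_l\,\mu^l_{\bar j}$. Hence
$$\p_{\bar j}\sigma_i=\mu^l_{\bar j}\,(\p_ls_i-k\phi_ls_i)=\mu^l_{\bar j}\,\nabla_ls_i,$$
where $\nabla$ is here the Chern connection. Since $\phi$ is the Fubini-Study metric of the $s_i$, we have $\sum_i\langle\nabla_ls_i,\nabla_qs_i\rangle=k\phi_{l\bar q}$. Therefore $\sum_i|\bp\sigma_i|^2=k|\mu|^2$.

Changing the extension of $s_i$ adds an arbitrary holomorphic section to $\sigma_i$. So we may take $\sigma_i$ orthogonal to the holomorphic sections. H\"ormander's estimate for $kL=K_X+(k+\kappa)L$ then gives
$$\int|\boldsymbol\sigma|^2dV_\phi\leq\frac1{k+\kappa}\int\sum_i|\bp\sigma_i|^2dV_\phi=\frac k{k+\kappa}N_\phi .$$
By Lemmas \ref{l:second} and \ref{l:bern} and by \eqref{e:usigma},
$$0\leq\kappa\big(B(Z_\phi)-N_\phi\big)\leq\frac1k\int|\boldsymbol\sigma|^2dV_\phi .\qedhere$$
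\end{proof}

We now average over the linear system. Let $\E$ denote the mean over $b$ in the unit sphere of $\C^{M+1}$, and put $s_b=\sum b_is_i$. Then $\phi_{s_b}\leq\phi$, and by Bertini's theorem $s_b$ has a smooth divisor for almost every $b$. Let $d(x,y)$ be the sine of the angle between two lines in $\C^{M+1}$. The next lemma is needed only for $\kappa=1$.

\begin{lemma}\label{l:kernel}
For a unit vector $x$ and a vector $\sigma$ in $\C^{M+1}$ put
$$F_{x,\sigma}(b)=\big(|b\cdot\sigma|+|\sigma|\,|b\cdot x|\big)\,|b\cdot x|^{-1-2/k}.$$
For $\beta\in(0,1)$ there are $C$ and $k_1$, depending only on $\beta$, such that for $k\geq k_1$
$$\E\,F_{x,\sigma}F_{y,\sigma'}\leq C(M+1)^{2/k}\,|\sigma|\,|\sigma'|\,d(x,y)^{-\beta}.$$
\end{lemma}
\begin{proof}
The product is homogeneous of degree $-4/k$ in $b$. By Jensen's inequality we may replace $b$ by a standard Gaussian vector, at the cost of the factor $(M+1)^{2/k}$. Then $\xi=b\cdot x$ and $\xi'=b\cdot y$ are standard complex Gaussians. We can write $\xi'=e\xi+d\xi''$, where $d=d(x,y)$, $|e|^2+d^2=1$, and $\xi''$ is independent of $\xi$.

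Put $\vartheta=\beta/2$ and fix $q$ with $1<q<2/(2-\vartheta)$. The conditional mean of $|\xi'|^{-q}$ given $\xi$ is at most $C(|e\xi|+d)^{-q}$. Moreover
$$|e\xi|+d\geq\tfrac12\min(|\xi|,1)^{1-\vartheta}d^{\vartheta}.$$
Since $q(2-\vartheta)<2$, it follows that the mean of $|\xi\xi'|^{-q}$ is at most $Cd^{-q\vartheta}\leq Cd^{-\beta}$. Now apply H\"older's inequality with the exponent $q/(1+2/k)$, which is bounded away from $1$ for large $k$. The remaining factors have Gaussian moments bounded by $C|\sigma|$ and $C|\sigma'|$.
\end{proof}

\begin{proposition}\label{p:average}
Let $\phi$ be a Fubini-Study metric of degree $k_0$, given by an embedding in $\PP^{M_1}$. Suppose that for some $\beta\in(0,1)$ and some $A$,
\begin{equation}\label{e:A}
\sup_{x\in X}\int_Xd(x,y)^{-\beta}\,dV_\phi(y)\leq A\,Z_\phi .
\end{equation}
Let $\epsilon>0$, and present $\phi$ in degree $k=jk_0$ by monomials. If $j$ is large in terms of $\epsilon$, $M_1$, $\beta$ and $A$ only, then
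$$\E\,|H_{s_b}-N_\phi|\leq\epsilon N_\phi .$$
\end{proposition}
\begin{proof}
Passing to monomials raises the cosine of the angle to the power $j$. So it increases $d$, and \eqref{e:A} remains true. By Proposition \ref{p:oneside} it suffices to prove that $\kappa(\E H_{s_b}-N_\phi)\leq\epsilon N_\phi$.

Use the extensions given by Proposition \ref{p:optimal}. Put
$$\phi_b^\rho=\frac1k\log\Big(|s_b|^2+\rho\sum|s_i|^2\Big),\qquad Z_b^\rho=Z_{\phi_b^\rho}.$$
By unitary invariance, for all $t$,
$$\E Z_b^\rho=\gamma_\rho Z_\phi,\qquad\gamma_\rho=\E\,(|b_0|^2+\rho)^{-\kappa/k}.$$
As $\rho\to0$ the constant $\gamma_\rho$ tends to
$$\gamma=\frac{\Gamma(1-\kappa/k)\,\Gamma(M+1)}{\Gamma(M+1-\kappa/k)}.$$
Since $M$ grows polynomially in $j$, we have $\gamma\to1$ as $j\to\infty$.

Suppose that $\kappa=-1$. Then $B$ is linear, so $\E B(Z_b^\rho)=\gamma_\rho B(Z_\phi)$. By Lemmas \ref{l:bern} and \ref{l:mono}, $B(Z_b^\rho)\leq2N_\phi$ for $\rho\leq1$. So Fatou's lemma, together with \eqref{e:HB}, \eqref{e:reg} and Proposition \ref{p:optimal}, gives
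$$\E H_{s_b}\geq\E B(Z_{s_b})\geq\gamma B(Z_\phi)\geq\gamma\Big(1-\frac1{k-1}\Big)N_\phi .$$

Suppose that $\kappa=1$. Then $B(Z_b^\rho)\geq0$, and $-\p\bp Z_\phi\leq B(Z_\phi)$. The same ingredients give
$$\E H_{s_b}\leq\liminf_{\rho\to0}\E B(Z_b^\rho)\leq\gamma\Big(1+\frac1{k-1}\Big)N_\phi+\limsup_{\rho\to0}\E\,\frac{|\p Z_b^\rho|^2}{Z_b^\rho}.$$
It remains to bound the last term. We have $Z_b^\rho\geq(1+\rho)^{-1/k}Z_\phi$ and $dV_{\phi_b^\rho}\leq|s_b|^{-2/k}dV_\phi$. As in \eqref{e:usigma}, the divergence of $V$ with respect to $dV_{\phi_b^\rho}$ has absolute value at most
$$\frac1k\cdot\frac{|b\cdot\boldsymbol\sigma|\,|s_b|+\rho|\boldsymbol\sigma|}{|s_b|^2+\rho}\leq\frac1k\Big(\frac{|b\cdot\boldsymbol\sigma|}{|s_b|}+|\boldsymbol\sigma|\Big).$$
Hence $|\p Z_b^\rho|\leq\frac1k\int F_{\mathbf s(x),\boldsymbol\sigma(x)}(b)\,dV_\phi(x)$. By Lemma \ref{l:kernel},
$$\E\,|\p Z_b^\rho|^2\leq\frac{C(M+1)^{2/k}}{k^2}\iint\frac{|\boldsymbol\sigma(x)|\,|\boldsymbol\sigma(y)|}{d(x,y)^{\beta}}\,dV_\phi(x)\,dV_\phi(y).$$
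By \eqref{e:A} the double integral is at most $AZ_\phi\int|\boldsymbol\sigma|^2dV_\phi\leq2AZ_\phi N_\phi$. So the last term is at most $CA(M+1)^{2/k}k^{-2}N_\phi$, and the coefficient tends to zero as $j\to\infty$.
\end{proof}

Condition \eqref{e:A} holds for any fixed $X$. It also holds uniformly in $t$ for a Fubini-Study metric on a stable non-collapsing degeneration. Indeed, the fibers have fixed degree. So Lelong's monotonicity formula bounds the volume of $X_t$ in a ball of radius $R$ in $\PP^{M_1}$ by $CR^{2n}$, and hence $\int d(x,\cdot)^{-1}\omega_\phi^n\leq C$. Now use (A) and H\"older's inequality, with $\beta=1-1/p$.

\begin{proof}[Proof of Theorem \ref{t:formula}]
The first inequality is Proposition \ref{p:oneside}. For the second, choose a Fubini-Study metric $\phi$ with $\phi_{KE}-\epsilon\leq\phi\leq\phi_{KE}$. This is possible by \cite{Tian90} on a fixed manifold, and by Lemma \ref{l:adm} in a degeneration. By Lemma \ref{l:mono}, $N_\phi$ and $\|\cdot\|_{WP}^2$ differ by a factor between $e^{-\epsilon}$ and $e^\epsilon$. The sections $s_b$ have K\"ahler-Einstein norm at most $1$. By Proposition \ref{p:average}, some $s_b$ with smooth divisor satisfies $|H_{s_b}-N_\phi|\leq\epsilon N_\phi$. Since $\epsilon$ is arbitrary, this proves the theorem.
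\end{proof}

\section{Exact asymptotics}

From now on we fix a stable non-collapsing degeneration, and write $N_\phi(t)=N_\phi(\p_t)$ and $H_s(t)=H_s(\p_t)$. Theorem \ref{t:asymp} is a special case of the following result, except for the inequality $a>0$, which is proved in Section \ref{ss:compare}.

\begin{proposition}\label{p:asymp}
There is a function $w(t)=|t|^{2a-2}|\log|t||^m$, with $a\in\mathbb Q$ and $m\in\mathbb Z$, such that for every admissible $\phi$ the limit
$$c(\phi)=\lim_{t\to0}\frac{N_\phi(t)}{w(t)}$$
exists and lies in $(0,\infty)$. Moreover $|\log c(\phi)-\log c(\phi')|\leq\sup_{X_0}|\phi-\phi'|$.
\end{proposition}
\begin{proof}
By Lemmas \ref{l:mono} and \ref{l:adm} it suffices to show that $N=N_\phi$ is of Hodge type when $\phi$ is a Fubini-Study metric. Fix $\epsilon\in(0,1/4)$, and choose the degree as in Proposition \ref{p:average}, uniformly in $t$. Call $b$ \emph{good} if $s_b$ satisfies the hypothesis of Lemma \ref{l:schmid}. Almost every $b$ is good. We have two properties.
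\begin{enumerate}
\item[(i)] For every good $b$, we have $\kappa(H_{s_b}(t)-N(t))\geq0$ for small $t\neq0$. This is Proposition \ref{p:oneside}.
\item[(ii)] For every sequence $t_j\to0$ there is a good $b$ such that $|H_{s_b}(t_j)/N(t_j)-1|\leq2\epsilon$ along a subsequence. This follows from Proposition \ref{p:average} and Fatou's lemma.
\end{enumerate}
For $b$ as in (ii), the function $H_{s_b}$ is of Hodge type by Lemma \ref{l:schmid}.

Suppose that $\kappa=-1$. Apply (ii) to any sequence, and let $w$ be the order of growth of the resulting function $H_{s_b}$. By (i) and (ii),
$$0<\liminf_{t\to0}N/w<\infty .$$
Next apply (ii) to a sequence along which $N/w$ tends to its upper limit, possibly infinite. This gives a vector $b'$. The limit of $H_{s_{b'}}/w$ exists in $[0,\infty]$. Using (ii) and then (i) we obtain
$$(1-2\epsilon)\limsup_{t\to0}\frac Nw\leq\lim_{t\to0}\frac{H_{s_{b'}}}w\leq\liminf_{t\to0}\frac Nw .$$
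Thus $N$ is comparable to $w$, and so $w$ does not depend on $\epsilon$. Letting $\epsilon\to0$ shows that $N/w$ converges.

If $\kappa=1$, apply the same argument to $1/N$ and $1/H_{s_b}$.
\end{proof}

\section{Localization of the energy}

\subsection{Convergence of the energy measures}

\begin{proposition}\label{p:measure}
Let $\phi$ be admissible, with $\omega_\psi\leq C\omega_\phi$ on the fibers, and let $\mu_t$ be the $\phi$-harmonic representative of the Kodaira-Spencer class. Then $w(t)^{-1}|\mu_t|^2dV_\phi$ converges weakly to a measure $\nu^\phi$ on $X_0$. For $f\in C^\infty(\PP^{M_0},\mathbb R)$,
\begin{equation}\label{e:nu}
\int f\,d\nu^\phi=-\kappa\,\frac d{d\tau}\Big|_{\tau=0}c(\phi+\tau f).
\end{equation}
\end{proposition}
\begin{proof}
For small $\tau$ the metric $\phi+\tau f$ is admissible. Its K\"ahler form and its volume form are within a factor $1+C|\tau|$ of those of $\phi$, uniformly in $t$. Let $\mu_{t,\tau}$ be its harmonic representative. The difference $\mu_{t,\tau}-\mu_t$ is exact, so it is orthogonal to $\mu_t$. In the $L^2$ norm of $\phi$ we thus have
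$$\|\mu_{t,\tau}-\mu_t\|^2=\|\mu_{t,\tau}\|^2-\|\mu_t\|^2\leq C|\tau|\,N_\phi(t).$$
Integrating \eqref{e:firstvar} in $\tau$ now gives, uniformly in $t$,
$$\frac{N_{\phi+\tau f}(t)-N_\phi(t)}{\tau\,w(t)}=-\frac\kappa{w(t)}\int_{X_t}f\,|\mu_t|^2dV_\phi+O(|\tau|^{1/2}).$$
For each $\tau$ the left hand side converges as $t\to0$, by Proposition \ref{p:asymp}. Letting $\tau\to0$ shows that the integral term converges and that \eqref{e:nu} holds. The measures have bounded mass, so they converge weakly.
\end{proof}

By Lemma \ref{l:adm} this applies to the K\"ahler-Einstein metrics, and it proves Theorem \ref{t:energy}(1).

\subsection{Comparison with fiber integrals}\label{ss:compare}

We identify a smooth function $\chi$ on $\PP^{M_0}\times\Delta$ with the relative volume form $\chi\,dV_\psi$.

By Barlet's theorem \cite{Barlet}, $I_\chi$ has an asymptotic expansion in the functions $t^p\bar t^q(\log|t|^2)^l$, which can be differentiated term by term. Here $p,q$ lie in a fixed discrete set of rational numbers which is bounded below, $p-q\in\mathbb Z$, and $0\leq l\leq n$. The coefficients are distributions in $\chi$. To apply the theorem, pass locally to the index one cover of $\X$, which has canonical singularities, and then to a log resolution. There $|t|^2I_\chi$ is the fiber integral of a smooth $(n,n)$-form.

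Since $I_\chi$ is continuous at $0$, every non-constant term has $p+q>0$. Let $d_0>0$ be the least value of $p+q$ among the non-harmonic terms which occur for some $\chi$. Let $w_0=|t|^{d_0-2}|\log|t||^{l_0}$ be the largest order of growth of the functions $\p\bp I_\chi$. Then
\begin{equation}\label{e:firstder}
\p I_\chi=O\big(1+|t|^{d_0-1}|\log|t||^n\big).
\end{equation}
If $w_0$ is bounded, then $d_0\geq2$ and $\p I_\chi$ is bounded. If $w_0$ is unbounded, then $|\p I_\chi|^2=o(w_0)$.

Let $\phi$ be a Fubini-Study metric on $\X$, presented in a large degree $k$. Choose sections $e_l$ of $kL$ which restrict to a basis of $H^0(X_t,kL)$ for all small $t$. For a small matrix $\tau=(\tau_{il})$, let $\phi_\tau$ be the Fubini-Study metric of the sections $s_i+\sum_l\tau_{il}e_l$, and put
$$Z(t,\tau)=\int_{X_t}dV_{\phi_\tau}.$$
Restricting to the complex line through $(t,0)$ in the direction $(\zeta,\tau)$, we obtain two Hermitian forms
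$$Q_t(\zeta,\tau)=B(Z),\qquad G_t(\zeta,\tau)=\int_{X_t}g(\phi_\tau)\,dV_\phi .$$
Up to the factor $1/k$, the integrand of $G_t$ is the squared normal velocity of the fiber in $\PP^M$. So $G_t$ vanishes on the \emph{scaling direction}, in which all the $s_i$ are multiplied by the same constant.

\begin{lemma}\label{l:coercive}
There is $c_1>0$ such that $G_t(0,\tau)\geq c_1|\tau|^2$ for all small $t$ and all $\tau$ in a fixed complement of the scaling direction. If $\X$ is smooth and $X_0$ is singular, then also $G_t(1,\tau)\geq c_1$ for all $\tau$.
\end{lemma}
\begin{proof}
The fibers converge smoothly on the regular part of $X_0$. By Fatou's lemma it suffices to examine a direction $(\zeta,\tau)$ whose normal velocity vanishes on $X_0^{reg}$. Such a direction gives a holomorphic vector field on $\X$ along $X_0^{reg}$ which projects to $\zeta\p_t$.

Suppose that $\X$ is smooth. Then the vector field extends over $X_0$, since $X_0$ is normal. At a singular point of $X_0$ we have $dt=0$, so $\zeta=0$.

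Whenever $\zeta=0$, we have a holomorphic vector field on $X_0^{reg}$. It vanishes because $\Aut(X_0)$ is finite. So the variation of $\mathbf s$ is a holomorphic multiple of $\mathbf s$, and hence a constant multiple.
\end{proof}

\begin{proposition}\label{p:compare}
For every large $k$ there are a constant $C$ and finitely many smooth functions $\chi_l$ such that
$$0\leq\kappa\big(B(Z_\phi)-N_\phi\big)\leq\frac{N_\phi}{k-1}+C\Big(1+\sum_l|\p I_{\chi_l}|^2\Big).$$
\end{proposition}
\begin{proof}
The first inequality is Lemma \ref{l:bern}. The $\tau$-derivatives of $Z$ at $\tau=0$ are fiber integrals of smooth functions. So the mixed terms of $Q_t$ between $(1,0)$ and $(0,\tau)$ are bounded by $CJ|\tau|$, where $J=1+\sum_l|\p I_{\chi_l}|$ for a finite list of functions $\chi_l$.

If $\kappa=-1$, then Lemma \ref{l:second} and \eqref{e:usigma}, applied to the trivial family, give
$$-Q_t(0,\tau)\geq k^{-2}\int\sum_i\Big|\sum_l\tau_{il}e_l\Big|^2dV_\phi\geq c_2|\tau|^2 .$$
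If $\kappa=1$, then $Q_t\geq G_t\geq0$ by Lemma \ref{l:bern}. The scaling direction is null for $Q_t$, so it lies in the kernel of $Q_t$. On a complement of this direction Lemma \ref{l:coercive} applies.

In both cases, completing the square gives
$$\kappa\,Q_t(1,\tau)\geq\kappa\,Q_t(1,0)-CJ^2\qquad\text{for all }\tau .$$
Now $Q_t(1,0)=B(Z_\phi)$. By Proposition \ref{p:optimal} there is a $\tau$ with $|Q_t(1,\tau)-N_\phi|\leq N_\phi/(k-1)$.
\end{proof}

Together with \eqref{e:firstder}, this shows that $N_\phi=O(|t|^{\delta-2})$ for some $\delta>0$. Hence $a>0$, and the proof of Theorem \ref{t:asymp} is complete.

\begin{proof}[Proof of Theorem \ref{t:energy}(2)]
If $w_0$ is bounded, then $N_\phi$ is bounded by Proposition \ref{p:compare}.

Suppose that $w_0$ is unbounded. Proposition \ref{p:compare} gives $N_\phi=O(w_0)$. Neither $N_\phi$ nor $Z_\phi$ depends on the degree in which $\phi$ is presented. So we may let $k\to\infty$, and we obtain
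\begin{equation}\label{e:lead}
N_\phi=-\p\bp Z_\phi+o(w_0)
\end{equation}
for every Fubini-Study metric $\phi$.

For each angle $\vartheta$ define a distribution by
$$T_\vartheta(\chi)=-\lim_{R\to0}w_0^{-1}\,\p\bp I_\chi(Re^{i\vartheta}).$$
By the definition of $w_0$, some $T_\vartheta$ is non-zero. By \eqref{e:firstder}, $T_\vartheta$ annihilates $t\chi$ and $\bar t\chi$. So it is a distribution on $\PP^{M_0}$. By \eqref{e:lead} and Proposition \ref{p:asymp},
\begin{equation}\label{e:T}
T_\vartheta\big(e^{-\kappa(\phi-\psi)}\big)=c(\phi)\lim_{t\to0}\frac w{w_0}.
\end{equation}

Let $f=P/|z|^{2j}$, where $P$ is a real bihomogeneous polynomial of bidegree $(j,j)$ in the coordinates of $\PP^{M_0}$. Let $k$ be $j$ times the degree of $\psi$. For small $\epsilon$,
$$\phi^\epsilon=\psi+\frac1k\log(1+\epsilon f)$$
is a Fubini-Study metric. Apply \eqref{e:T} to $\phi^\epsilon$ and differentiate at $\epsilon=0$. We use \eqref{e:nu} and the Lipschitz bound for $c$ in Proposition \ref{p:asymp}. The result is
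$$T_\vartheta(f)=\Big(\lim_{t\to0}\frac w{w_0}\Big)\int f\,d\nu^\psi .$$
The functions $f$ are dense in $C^\infty(\PP^{M_0},\mathbb R)$. Since some $T_\vartheta$ is non-zero, $\lim w/w_0\neq0$. Hence $w=w_0$, and $T_\vartheta=\nu^\psi$ for every $\vartheta$.

So the limit $\mathfrak m$ exists, and it is given by a positive measure. It is supported on $\Sing X_0$, because $I_\chi$ is smooth when $\pi$ is a submersion on the support of $\chi$. Equation \eqref{e:T} now reads
$$c(\phi)=\mathfrak m(dV_\phi).$$
By Lemma \ref{l:adm} and Proposition \ref{p:asymp}, this identity extends to all admissible $\phi$. Differentiating it by means of \eqref{e:nu} gives $\int f\,d\nu^\phi=\mathfrak m(f\,dV_\phi)$. It remains to take for $\phi$ the K\"ahler-Einstein metrics.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:minexp}]
Since $\X$ is smooth, the archimedean zeta function of $t$ is the meromorphic continuation of
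$$\mathcal Z_\chi(s)=\int_\Delta|t|^{2s}I_\chi(t)\,i\,dt\wedge d\bar t,$$
where $\chi$ has compact support. A term $|t|^{2p}(\log|t|^2)^l$ in the expansion of $I_\chi$ gives a pole of order $l+1$ at $s=-1-p$. The terms with $p\neq q$ do not contribute.

By Davis-L\H orincz-Yang \cite[Theorem 1.1]{DLY}, the largest pole of the distribution $\chi\mapsto\mathcal Z_\chi(s)/\Gamma(s+1)$ is $-\tilde\alpha$, and its order is $r$. We have $\tilde\alpha>1$, because $I_\chi$ is continuous. So the largest order of growth of the circle means of $\p\bp I_\chi$ is
$$|t|^{2\tilde\alpha-4}|\log|t||^{r-1}\quad\text{if }\tilde\alpha<2,\qquad|\log|t||^r\quad\text{if }\tilde\alpha=2 .$$
If $\tilde\alpha>2$, the circle means are bounded.

By Theorem \ref{t:energy}(2), an unbounded leading term does not depend on $\arg t$, so it is detected by the circle means. This proves the first two cases, and shows that $N_\phi$ is bounded if $\tilde\alpha>2$.

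For the lower bound in the last case, take $\tau$ as in Proposition \ref{p:optimal}. Lemmas \ref{l:coercive} and \ref{l:bern} give
$$c_1\leq G_t(1,\tau)\leq\kappa\big(Q_t(1,\tau)-N_\phi\big)\leq N_\phi .$$
Hence $w=1$.
\end{proof}

\section{Discussion}\label{s:discussion}

\subsection{Fano limits with automorphisms}

K-stability of $X_0$ was used in two places. It makes the K\"ahler-Einstein metrics admissible, and it makes $\Aut(X_0)$ finite in Lemma \ref{l:coercive}. For $\kappa=1$ the inequality $a>0$ already follows from Lemma \ref{l:bern}. So Theorems \ref{t:formula}, \ref{t:asymp} and \ref{t:energy}(1) hold for any log terminal Fano central fiber, provided that the K\"ahler-Einstein metrics are admissible in the given model.

For a strictly K-polystable limit, the K\"ahler-Einstein embeddings may drift along $\Aut(X_0)$. We do not know how to control this drift.

\begin{conjecture}
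For every algebraic one-parameter family of K\"ahler-Einstein Fano manifolds with non-zero Kodaira-Spencer class, $\|\p_t\|_{WP}^2=(c+o(1))|t|^{2a-2}|\log|t||^m$ with $c>0$, $a\in\mathbb Q_{>0}$ and $m\in\mathbb Q$.
\end{conjecture}

\subsection{The bubbles}

Suppose that a bubble forms at an isolated singular point, at the length scale $R(t)$, and that $|t\mu_t|$ is of unit size on it. It then contributes about $R(t)^{2n}$ to $|t|^2\|\p_t\|^2_{WP}$. This heuristic suggests a direct link between the exponent $a$ and the bubble tree of \cite{Sun}.

\begin{question}
Suppose that $X_0$ has isolated singularities, $a<1$ and $m=0$. Is there a bubble at the exact scale $|t|^{a/n}$ which carries a definite part of the energy? Can $a$ be computed from the algebraic bubbles of \cite{Odaka}?
\end{question}

A drift along the automorphism group of the tangent cone is also the difficulty that \cite[Section 5.1]{Sun} points out in the conjecture on minimal bubbles. It is natural to ask whether a version of Theorem \ref{t:formula} for Calabi-Yau cones describes that drift in terms of limit mixed Hodge structures.

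\end{document}
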